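\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\Riem}{\mathrm{Riem}}
\newcommand{\val}{\mathrm{val}}
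\newcommand{\lin}{\mathrm{lin}}

\begin{document}
\title[Stability of the cosmic string]
{Global nonlinear stability of the straight cosmic string}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider the flat spacetime $\R^{1,1}\times C_\beta$, where $C_\beta$ is a two-dimensional cone of angle $2\pi\beta<2\pi$. We study the Einstein vacuum equations near this singular solution, for small data that are Schwarzschild outside a bounded set. For every cone angle, and with no symmetry assumption, we construct a global development that keeps the conical singularity, has a regular null infinity and decays to the flat cone.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main result}

This paper concerns the long-time behaviour of vacuum spacetimes with a conical singularity along a timelike surface. We prove that the basic example, the straight cosmic string, is nonlinearly stable.

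\subsection{The setting and motivations}
Fix $0<\beta<1$ and put $k=1/\beta$. The cosmic string spacetime is $\cM=\R^{1,1}\times C_\beta$, with the metric
\[
\eta=dT^2-dY^2-d\varrho^2-\varrho^2d\varphi^2,\qquad \varrho>0,\quad \varphi\in\R/2\pi\beta\Z .
\]
It is the gravitational field of an infinitely thin string, of mass $(1-\beta)/4$ per unit length, placed at $\varrho=0$ \cite{Vi}. The string itself is not part of $\cM$.

The dynamics of such a string is not covered by the usual Cauchy theory. Geroch and Traschen \cite{GT} showed that strings lie outside their class of metrics with distributional curvature. Unruh, Hayward, Israel and McManus \cite{UHIM} found that the curvature becomes unbounded near a curved string when $\beta>1/2$, which is the range of physical interest. Exact travelling waves were constructed in \cite{Ga}, and the linearized scattering of gravitational waves was computed in \cite{NII}. For linear waves on a fixed singular background we refer to \cite{CT,VW,Wi,SV,Hi}. Vickers and Wilson \cite{VW} showed that the string does not disrupt the evolution of test fields, and left open the same question for the nonlinear Einstein equations.

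When there is no string, global stability is due to Friedrich \cite{Fr} for hyperboloidal data and to Christodoulou and Klainerman \cite{CK} for asymptotically flat data. Data that are Schwarzschild outside a compact set were constructed in \cite{Co,CD} and evolved in \cite{CD,LR}. N\"utzi \cite{Nu} recently extended the conformal method to data that decay to Kerr. These theorems say something about strings in two special situations. If $k$ is an integer, one can pass to a smooth finite cover. If the perturbation is axisymmetric, one can change the period of $\varphi$. We know of no earlier global stability result for the conical spacetime outside these situations.

\subsection{Global stability of the cosmic string}
We write
\[
X=(T,\bX)=(T,\varrho\cos\varphi,\varrho\sin\varphi,Y),\qquad R=|\bX| .
\]
These Cartesian coordinates are defined locally, up to a rotation about the string. Every construction on Minkowski space that commutes with these rotations therefore makes sense on $\cM$.

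A \emph{coframe} is an invertible endomorphism field $\theta=\theta^a\otimes\partial_{X^a}$ of $T\cM$. Its metric is $g=\eta_{ab}\theta^a\theta^b$, and $\theta^\perp=(\theta^1,\theta^2)$ is its transversal part. For example,
\begin{equation}\label{static}
\theta^0=\Big(1-\frac{2M}R\Big)^{\frac12}dT,\qquad
\theta^j=dX^j+\Big(\Big(1-\frac{2M}R\Big)^{-\frac12}-1\Big)\frac{X^j}R\,dR
\end{equation}
gives the Schwarzschild metric pierced by a string \cite{AFV}.

Let $V^\alpha$ denote products of the vector fields $\partial_T,\partial_Y,\varrho\partial_\varrho,\partial_\varphi$, acting on components in the flat polar orthonormal frame. If $\omega$ is the Levi-Civita connection matrix of $\theta$, we set
\[
[\theta]_{n,\delta}=\sum_{|\alpha|\le n}\Big(|V^\alpha(\theta-dX)|+\frac{|V^\alpha(\theta-dX)^\perp|}{\varrho}
+|V^\alpha\omega|+\varrho^{1-\delta}|V^\alpha\Riem|\Big).
\]
Boundedness of this function, for some $\delta>0$, is our notion of a conical singularity of angle $2\pi\beta$. It implies that the curvature is square integrable up to the string, and that the holonomy of a small circle around the string tends to that of $\eta$.

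\begin{definition}\label{def:data}
Fix $N\ge8$ and $0<\delta_0\le1$. An initial datum of size $\eps$ is a $C^{N+4}$ coframe $\theta_0$ on $\cM\cap\{|T|<1\}$, with metric $g_0$, such that:
\begin{itemize}
\item[(a)] $[\theta_0]_{N+1,\delta_0}+\varrho^{1-\delta_0}\sum_{|\alpha|\le N}|V^\alpha\nabla\Ric(g_0)|\le\eps$ for $R\le2$;
\item[(b)] $\Ric(g_0)$ and its derivatives of order at most $N+1$ vanish at $T=0$;
\item[(c)] $\theta_0$ is given by \eqref{static} for $R\ge1$, with $|M|\le\eps$.
\end{itemize}
\end{definition}

Condition (b) says that $g_0$ is a formal solution at $T=0$, so it contains the constraint equations. Condition (a) contains the compatibility conditions at the string, of the kind present in any initial-boundary value problem. Proposition \ref{prop:data} gives an infinite-dimensional family of such data.

Choose a smooth function $\Lambda(R)$ that vanishes for $R\le2$, satisfies $\Lambda'=2M/(R-2M)$ for $R\ge3$, and is $O(M)$ with its derivatives in between. We put
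\[
T_*=T+4-\Lambda(R),\qquad X_*=(T_*,\bX),\qquad u=T_*-R,\qquad v=T_*+R .
\]

\begin{theorem}\label{thm:main}
Let $0<\beta<1$, and let $\delta$ satisfy
\begin{equation}\label{delta}
0<\delta<\min\{\delta_0,k-1\},\qquad \delta\le1/2 .
\end{equation}
There are $\eps_0,C>0$ with the following property. For every initial datum of size $\eps\le\eps_0$ there is a $C^{N-3}$ coframe $\theta$ on $\cM\cap\{T\ge0\}$, with metric $g$, such that:
\smallskip

$\mathrm{(i)}$ $\Ric(g)=0$, and $g$ and $g_0$ induce the same first and second fundamental forms on $\{T=0\}$. The functions $[\theta]_{N-4,\delta}$ and $|\theta^{-1}|$ are bounded on bounded sets, up to the string.
\smallskip

$\mathrm{(ii)}$ For $u\le0$ the metric is that of \eqref{static}. For $u\ge0$,
\begin{equation}\label{decay}
|\theta-dX_*|\le\frac{C\eps\, v}{(1+u)^2},\qquad
|\omega|\le\frac{C\eps}{(1+u)^2},\qquad
|\Riem|\le\frac{C\eps\,\varrho^{\delta-1}}{v^{\delta}(1+u)^{4+\delta}} .
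\end{equation}
Here the one-forms are measured in the coordinates $X_*$, and the curvature in the coframe $\theta$.
\smallskip

$\mathrm{(iii)}$ Every future-inextendible causal geodesic is future complete, unless it reaches the string at a finite affine parameter. Away from the string, $g$ has a $C^{N-3}$ conformal extension across future null infinity.
\end{theorem}

\begin{remark}
Reversing time gives the same statement on $\{T\le0\}$. The theorem is the analogue for strings of the results of \cite{CD,LR}. It covers every positive deficit angle, although $\eps_0$ depends on $\beta$.
\end{remark}

\begin{remark}
The solution is the unique small fixed point of a gauge-fixed problem. We do not prove uniqueness up to isometry among all conical solutions with the same data, and we do not treat data that are only asymptotically Schwarzschild.
\end{remark}

We now describe the proof. Following Friedrich \cite{Fr}, we use a conformal inversion to turn the global problem into a small-data problem on a bounded region. The unknowns are the rescaled Weyl spinor and a connection with values in the Poincar\'e algebra. Up to a change of parametrization, these are the variables of N\"utzi \cite{Nu}, which build on \cite{RT}. The equations for them are regular at null infinity.

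The new difficulty is at the string. In the first angular mode the curvature behaves like $\varrho^{k-2}$, which is unbounded for $\beta>1/2$. If the metric were recovered by integrating the curvature in time, it would be unbounded too. We recover it instead with a homotopy operator for the exterior derivative that gains almost one power of the distance to the string. Its main part integrates \emph{around} the string. This is possible in the first angular mode because $k\ne1$. In the resulting gauge, the Bianchi equations differ from the flat ones only by derivatives tangent to the string, and conormal energy estimates in the spirit of \cite{Ra} apply. The same gain offsets the singular curvature when we propagate the constraints.

Section \ref{sec:2} introduces the function spaces and the homotopy operator, and Section \ref{sec:3} contains the linear estimates. In Section \ref{sec:4} we rewrite the Einstein equations. We solve the reduced system in Section \ref{sec:5} and propagate the constraints in Section \ref{sec:6}. Section \ref{sec:7} proves Theorem \ref{thm:main} and constructs initial data.

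\section{Conormal spaces and the homotopy operator}\label{sec:2}

In this section and the next we work on a second copy of $\cM$, with coordinates
\[
x=(t,\bx)=(t,r\cos\varphi,r\sin\varphi,y).
\]
It will be the target of the inversion. We fix a smooth even function $f<0$ that is nonincreasing on $[0,\infty)$, is constant for large arguments, and satisfies $\sup|f'|<1$. A field is called \emph{forward} if it vanishes for $t<f(|\bx|)$. We put
\[
\Omega=t^2-|\bx|^2,\qquad \cD=\{f(|\bx|)<t<-|\bx|\},\qquad
\cD_{\kappa,\tau}=\cD\cap\{\Omega>\kappa,\ t<\tau\}.
\]
The set $\cD$ is bounded. A \emph{cutoff} is a rotation-invariant function in $C_c^\infty(\R^{1+3})$. We fix a cutoff $\chi$ equal to $1$ near $\overline{\cD}$.

\subsection{Conormal spaces}
From now on $V_j$ denotes one of the commuting fields $\partial_t,\partial_y,r\partial_r,\partial_\varphi$, acting on polar components. Let $\|\cdot\|$ be the norm of $L^2(e^{-2t}r\,dr\,d\varphi\,dy\,dt)$, and let $\|w(r)\|$ be the norm of $L^2(e^{-2t}d\varphi\,dy\,dt)$ at fixed $r$. Define
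\begin{align*}
\|w\|_{H^n}&=\sum_{|\alpha|\le n}\|V^\alpha w\|,\qquad
\|w\|_{\cF^n}=\|w\|_{H^n}+\|r^{-\delta}w\|_{H^{n-1}},\\
\|a\|_{\cA^n}&=\|r^{\delta-1}a\|_{H^n}+\sum_{|\alpha|\le n-1}\sup_r\|V^\alpha a(r)\| .
\end{align*}
Curvatures will lie in $\cF^n$ and connections in $\cA^n$. Elements of $\cA^n$ are always supported in a fixed bounded set, on which constants may depend.

\begin{lemma}\label{lem:prod}
Let $n\ge7$. On bounded sets,
\begin{equation}\label{sob}
\begin{gathered}
|V^\alpha w|\lesssim r^{-1}\|w\|_{H^n},\qquad |V^\alpha a|\lesssim\|a\|_{\cA^n}\qquad(|\alpha|\le n-3),\\
|V^\alpha w|\lesssim r^{\delta-1}\|w\|_{\cF^n}\qquad(|\alpha|\le n-4).
\end{gathered}
\end{equation}
For fields with support in a fixed bounded set, $rH^n\subset\cA^n\subset\cF^n$. Multiplication is bounded as a map $\cA^n\times\cA^n\to\cA^n$ and as a map $\cA^n\times\cF^n\to\cF^n$. Moreover,
\begin{equation}\label{comm}
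\|V^\alpha a\,V^{\alpha'}w\|\lesssim\|a\|_{\cA^n}\|w\|_{\cF^n}
\quad\text{if } |\alpha|,|\alpha'|\le n,\ |\alpha|+|\alpha'|\le n+1 .
\end{equation}
\end{lemma}

\begin{proof}
On bounded sets, $\|w\|_{H^n}$ is equivalent to the ordinary Sobolev norm of $rw$ in the variables $(t,y,\log r,\varphi)$. Sobolev's inequality in four variables gives the bounds for $w$, and in three variables it gives the bound for $a$. The trace inequality gives $rH^n\subset\cA^n$. The inclusion $\cA^n\subset\cF^n$ holds because $\delta\le1/2$.

In a derivative of order at most $n$ of a product of two elements of $\cA^n$, one factor is bounded by \eqref{sob}. So $\cA^n$ is an algebra. In \eqref{comm}, if $|\alpha|\le n-3$ then $V^\alpha a$ is bounded. Otherwise $|\alpha'|\le3\le n-4$, and we use $|V^{\alpha'}w|\lesssim r^{\delta-1}\|w\|_{\cF^n}$.

It remains to estimate $r^{-\delta}V^\alpha a\,V^{\alpha'}w$ for $|\alpha|+|\alpha'|\le n-1$ and $|\alpha|\ge n-2$. We put $V^\alpha a$ in $L^\infty_rL^2_{t,y,\varphi}$ and $r^{-\delta}V^{\alpha'}w$ in $L^2_{r\,dr}L^\infty_{t,y,\varphi}$.
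\end{proof}

\subsection{The homotopy operator}
Let $\fp$ be the Poincar\'e algebra. Under rotations about the string it splits as $\fp_0\oplus\fp_1$. The four-dimensional summand $\fp_0$ is fixed, and $\fp_1$ consists of three copies of the transversal plane $\R^2$. Thus $\fp$ defines a flat bundle on $\cM$. We write $d$ for the exterior derivative of $\fp$-valued forms.

The operator $\cL=d\iota_{\partial_\varphi}+\iota_{\partial_\varphi}d$ acts on each circle around the string separately. Its eigenvalues are $ikm$ on $\fp_0$ and $i(km\pm1)$ on $\fp_1$, with $m\in\Z$. Since $k>1$, its kernel consists exactly of the $\fp_0$-valued forms that do not depend on $\varphi$. Let $\Pi$ be the projection onto this kernel, and write
\[
\Pi G=G'+G'',\qquad \iota_{\partial_\varphi}G'=0,\qquad d\varphi\wedge G''=0 .
\]
Let $\sigma_s(t,y,r,\varphi)=(t-s,y,r+s,\varphi)$ and $\lambda_s(t,y,r,\varphi)=(t,y,sr,\varphi)$. We define $\cK=\cK_1+\cK_2+\cK_3$ by
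\begin{equation}\label{K}
\begin{gathered}
\cK_1G=\iota_{\partial_\varphi}\cL^{-1}(1-\Pi)G,\\
\cK_2G=\int_0^\infty\sigma_s^*\iota_{\partial_t-\partial_r}G'\,ds,\qquad
\cK_3G=\int_0^1\lambda_s^*\iota_{r\partial_r}G''\,\frac{ds}s .
\end{gathered}
\end{equation}

\begin{proposition}\label{prop:K}
Let $G$ be a $\fp$-valued form supported in a fixed bounded set.
\smallskip

$\mathrm{(i)}$ We have $\|r^{\delta-1}\chi\cK G\|\lesssim\|G\|$, and $\|\chi\cK G\|_{\cA^n}\lesssim\|G\|_{\cF^n}$ for $n\ge7$. If $|G|\le r^{-\gamma}$ with $1<\gamma<2$, then $|\cK G|\lesssim r^{1-\gamma}$.
\smallskip

$\mathrm{(ii)}$ If $G$ is $C^1$ and $|G|+r|dG|\lesssim r^{\delta-1}$, then $G=d\cK G+\cK dG$.
\smallskip

$\mathrm{(iii)}$ Let $\pi:\fp\to\R^2$ be a rotation-equivariant linear map that depends only on $(t,y)$. Then $\pi\cK G=\cK_1\pi G$. The operator $r^{-1}\cK_1$ is bounded on $L^2$ of each circle, and on $\cA^n$.
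\smallskip

$\mathrm{(iv)}$ If $G$ is forward, so is $\cK G$. In that case the restriction of $\cK G$ to $\cD_{\kappa,\tau}$ depends only on the restriction of $G$ to $\cD_{\kappa,\tau}$.
\end{proposition}

\begin{proof}
The operator $r^{-1}\cK_1$ is a Fourier multiplier in $\varphi$ with square summable symbol. So it is bounded on $L^2$ and $L^\infty$ of each circle, and it commutes with every $V_j$. Together with $rH^n\subset\cA^n$, this proves (i) for $\cK_1$. It also gives (iii), since $\pi$ annihilates $\fp_0$ and commutes with $\cL$.

The form $G''$ contains the factor $d\varphi$, so $|\lambda_s^*G''|\le s\,|G''|\circ\lambda_s$ for $s\le1$. The same holds for $\iota_{r\partial_r}G''$, whence
\[
|\cK_3G|\le r\int_0^1s\,|G''|\circ\lambda_s\,ds .
\]
This gives the pointwise bound and, by Minkowski's inequality, $\|r^{-1}\cK_3G\|\le\|G\|$. As $\cK_3$ commutes with translations and with dilations in $r$, it maps $H^n$ to $rH^n$.

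The operator $\cK_2$ acts on components through $Iw=\int_0^\infty w\circ\sigma_s\,ds$. If $w$ vanishes for $r\ge r_0$, then
\begin{equation}\label{ray}
\|Iw(r)\|\le\int_r^{r_0}\|w(r')\|\,dr'\lesssim
\min\big\{(\log(r_0/r))^{1/2}\|w\|,\ \|r^{-\delta}w\|\big\}.
\end{equation}
In particular $\|r^{\delta-1}Iw\|\lesssim\|w\|$. We also have
\[
r\partial_r(w\circ\sigma_s)=\frac r{r+s}(r\partial_rw)\circ\sigma_s,
\]
and all $r\partial_r$-derivatives of $r/(r+s)$ are bounded. So \eqref{ray} controls both parts of the $\cA^n$ norm. The pointwise bound is immediate, and (i) is proved.

The exterior derivative preserves the three summands $(1-\Pi)G$, $G'$ and $G''$. On each of them, (ii) is Cartan's formula. There is no boundary term, because $\sigma_s^*G'=0$ for large $s$ and $\lambda_s^*G''=O(s^\delta)$ as $s\to0$.

Finally, the set $\{t<f(|\bx|)\}$ is preserved by rotations, by $\sigma_s$ for $s\ge0$, and by $\lambda_s$ for $s\le1$. The same is true of $\{t<-|\bx|,\ \Omega>\kappa,\ t<\tau\}$. This proves (iv).
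\end{proof}

\section{Estimates for the Weyl system on the cone}\label{sec:3}

We now study the linear equation that will govern the curvature. We use two-spinors as in \cite{PR}.

\subsection{The flat operator}
Let $\Psi_{ABCD}$ be symmetric in $BCD$, so that it has eight complex components. Identify primed with unprimed indices by means of $\partial_t$. Up to a constant factor, the operator $\Psi\mapsto\partial^{AA'}\Psi_{ABCD}$ is then the Weyl operator
\[
P_0=\partial_t+\sigma^3\partial_y+D,\qquad D=\sigma^1\partial_{x^1}+\sigma^2\partial_{x^2},
\]
where the Pauli matrices act on the first index.

This operator splits into four $2\times2$ blocks. In each block the two components $(p,q)$ have spins $\pm(j,j+1)$ about the string, with $j\in\{0,1\}$. In the polar frame, on the Fourier mode $e^{\pm ikm\varphi}$,
\[
D(p,q)=(\bar{\mathfrak d}q,\mathfrak dp),\qquad
\mathfrak d=\partial_r+\frac{\nu+1}r,\qquad
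\bar{\mathfrak d}=\partial_r-\frac\nu r,\qquad \nu=km-j-1 .
\]
For $p\in C_c^\infty(\{r>0\})$, integration by parts gives $\|\mathfrak dp\|=\|\partial_\perp p\|$, where $\partial_\perp$ is the flat transversal gradient. We give $\mathfrak d$ its minimal closed domain, and $\bar{\mathfrak d}=-\mathfrak d^*$ its maximal domain. Then $D$ is skew-adjoint. Its domain is invariant under the flows of the $V_j$ and under multiplication by cutoffs.

\begin{lemma}\label{lem:hardy}
If $\Psi\in\mathrm{Dom}\,D$, then $\|r^{-\delta}\Psi\|\lesssim\|\Psi\|+\|D\Psi\|$. The right side also bounds the $L^2$ norm of the transversal gradient of every component of spin $0$ or $\pm1$.
\end{lemma}

\begin{proof}
The assertions are clear away from $r=0$, so we may assume that $\Psi$ is supported in $r\le1$. For $p$ they follow from $\|\mathfrak dp\|=\|\partial_\perp p\|$ and
\begin{equation}\label{log}
\|p(r)\|\le|\log r|^{1/2}\|\partial_rp\| .
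\end{equation}
Consider one Fourier mode of $q$, and put $h=\bar{\mathfrak d}q$. If $m\le0$, then $\nu\le-1$ and $r^\nu$ is not square integrable near $0$. If $m\ge1$, then $\nu\ge k-j-1$. In these two cases, respectively,
\[
q=r^\nu\int_0^rs^{-\nu}h\,ds,\qquad q=-r^\nu\int_r^\infty s^{-\nu}h\,ds .
\]
Young's inequality in the variable $\log r$ gives, in both cases,
\[
\|r^{-\gamma}q\|\le|\nu+1-\gamma|^{-1}\|r^{1-\gamma}h\|,\qquad 0<\gamma\le1,\quad \gamma<k-j .
\]
By \eqref{delta} we may take $\gamma=\delta$. When $j=0$ we may also take $\gamma=1$. This gives $\|\nu q/r\|\le\|h\|$, and hence $\|\partial_rq\|\le2\|h\|$.
\end{proof}

Let $\cY^n$ be the space of $\Psi\in H^n$ such that $V^\alpha\Psi\in\mathrm{Dom}\,D$ for $|\alpha|\le n-1$. Its norm is $\|\Psi\|_{H^n}+\|D\Psi\|_{H^{n-1}}$. The operator $D$ commutes with $\partial_t,\partial_y,\partial_\varphi$, and $[D,r\partial_r]=D$. So Lemma \ref{lem:hardy} gives $\cY^n\subset\cF^n$.

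\subsection{Tangential perturbations}

\begin{proposition}\label{prop:lin}
Let $n\ge7$ and $\cB=\sum_jb^jV_j+b$. Suppose that the matrices $b^j$ are Hermitian, and that $b^j$ and $b$ have sufficiently small norms in $\cA^n$. Then for every $G\in H^n$ there is a unique $\Psi\in\cY^1$ with $(P_0+\cB)\Psi=G$. It satisfies
\begin{equation}\label{lin}
\|\Psi\|_{\cY^n}\lesssim\|G\|_{H^n},
\end{equation}
and it is forward if $G$ is forward.
\end{proposition}

\begin{proof}
Let $\mu$ bound the norms of the coefficients.
\smallskip

{\bf Step 1:} We first take $\cB=0$. Conjugate by $e^t$ and take the Fourier transform in $(t,y)$. This realizes $P_0-1$ as a skew-adjoint operator, so $P_0$ has a bounded inverse. The inverse commutes with translations in $t,y,\varphi$.

If $G\in H^1$ and $\Psi=P_0^{-1}G$, then $\partial_t\Psi$ and $\partial_y\Psi$ are square integrable, and so $\Psi\in\mathrm{Dom}\,D$. Differentiating the identity $P_0\lambda_s^*\Psi=\lambda_s^*(G+(s-1)D\Psi)$ at $s=1$ gives
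\[
r\partial_r\Psi=P_0^{-1}(r\partial_rG+D\Psi),\qquad D\Psi=G-(\partial_t+\sigma^3\partial_y)\Psi .
\]
Here $\lambda_s^*$ acts on components. By induction on $n$, the inverse maps $H^n$ boundedly into $\cY^n$, and $V^\alpha\Psi\in\mathrm{Dom}\,P_0$ for $|\alpha|\le n$.
\smallskip

{\bf Step 2:} We prove existence. For $0<h\le1$, define $\cB_h$ by replacing each $V_j$ in $\cB$ with $(e^{hV_j}-e^{-hV_j})/2h$. The flow $e^{hV_j}$ is a unitary operator multiplied by $1+O(h)$. Since $b^j$ is Hermitian and $|b^j|+|Vb^j|+|b|\lesssim\mu$, we have
\[
|\mathrm{Re}\langle\cB_hw,w\rangle|\lesssim\mu\|w\|^2
\]
uniformly in $h$. For small $\mu$ and $0\le s\le1$ it follows that
\begin{equation}\label{accr}
\mathrm{Re}\langle(P_0+s\cB_h)w,w\rangle\ge\tfrac12\|w\|^2,\qquad w\in\mathrm{Dom}\,P_0 .
\end{equation}

Let $\Psi\in P_0^{-1}H^n$ and $G=(P_0+s\cB_h)\Psi$. We apply \eqref{accr} to $V^\alpha\Psi$ for $|\alpha|\le n$. By \eqref{comm}, uniformly in $h$,
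\[
\|[V^\alpha,\cB_h]\Psi\|+\|\cB_h\Psi\|_{H^{n-1}}\lesssim\mu\|\Psi\|_{\cY^n} .
\]
The commutator $[V^\alpha,P_0]\Psi$ is a linear combination of terms $V^{\alpha'}D\Psi$. In each of them $|\alpha'|\le n-1$, and $V^{\alpha'}$ has fewer factors $r\partial_r$ than $V^\alpha$. We substitute
\begin{equation}\label{Dsub}
D\Psi=G-s\cB_h\Psi-(\partial_t+\sigma^3\partial_y)\Psi .
\end{equation}
Let $Q_i$ be the sum of the norms $\|V^\alpha\Psi\|$ with $|\alpha|\le n$ and at most $i$ factors $r\partial_r$, and let $Q_{-1}=0$. We obtain
\[
Q_i\lesssim\|G\|_{H^n}+\mu\|\Psi\|_{\cY^n}+Q_{i-1},\qquad 0\le i\le n .
\]
Together with \eqref{Dsub}, this proves \eqref{lin} for small $\mu$, uniformly in $s$ and $h$.

For fixed $h$, the operator $\cB_h$ is bounded from $P_0^{-1}H^n\subset\cF^n$ to $H^n$. The method of continuity in $s$ therefore solves $(P_0+\cB_h)\Psi_h=G$. A weak limit in $\cY^n$, as $h\to0$, solves the original equation.
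\smallskip

{\bf Step 3:} Letting $h\to0$ in \eqref{accr} gives the same inequality for $P_0+\cB$ on $\cY^1$. This proves uniqueness.

Suppose that $G$ is forward. Let $\phi=\phi(t-f(|\bx|))$, where $\phi$ is smooth, nonincreasing, positive on $(-\infty,0)$, constant near $-\infty$, and zero on $[0,\infty)$. Then $\phi G=0$. Because $\sup|f'|<1$ and $\mu$ is small, the matrix $[P_0+\cB,\phi]$ equals $\phi'$ times a positive Hermitian matrix. Hence
\[
\tfrac12\|\phi\Psi\|^2\le\mathrm{Re}\langle[P_0+\cB,\phi]\Psi,\phi\Psi\rangle\le0 ,
\]
and $\Psi$ is forward.
\end{proof}

\section{The Einstein equations and the conformal inversion}\label{sec:4}

The computations of this section are local, and the string plays no role in them. The regularity at null infinity of this kind of formulation is due to N\"utzi \cite{Nu}. We verify directly what we need. From here on, $X$ stands for the coordinates $X_*$.

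\subsection{The Poincar\'e connection}
Let $K_I$ be a basis of $\fp$, viewed as affine vector fields $X\mapsto m_IX+p_I$ or as $5\times5$ affine matrices. For a $\fp$-valued form $\Phi=\Phi^IK_I$, write
\[
\Phi^{\val}=\Phi^IK_I(X),\qquad \Phi^{\lin}=\Phi^Im_I
\]
for its value at the base point and its linear part. A $\fp$-valued one-form $\Gamma$ determines
\begin{equation}\label{theta}
\theta=dX+\Gamma^{\val},\qquad \omega=\Gamma^{\lin} .
\end{equation}
Conversely, a coframe and a metric connection determine $\Gamma$. We write $\nabla$ for the connection $\omega$, which may have torsion, and $e_a=\theta^{-1}\partial_{X^a}$ for the frame. We identify frame components of tensors and spinors with Cartesian components of flat ones.

Put $a^I=\Gamma^I\circ\theta^{-1}$. Then \eqref{theta} gives
\begin{equation}\label{nabla}
e_b=\partial_b-a^I_bK_I,\qquad \nabla_b=\partial_b-a^I_b\cL_{K_I},
\end{equation}
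where $\cL_{K_I}$ is the Lie derivative.

Let $F=d\Gamma+\Gamma\wedge\Gamma$. By Cartan's structure equations, $F^{\val}$ is the torsion $\mathsf T$ and $F^{\lin}$ is the curvature $\mathsf R$. For any two-form $\Phi$, matrix multiplication shows that $d_\Gamma\Phi=d\Phi+[\Gamma,\Phi]$ satisfies
\begin{equation}\label{dGamma}
(d_\Gamma\Phi)^{\lin}=d_\omega\Phi^{\lin},\qquad
(d_\Gamma\Phi)^{\val}=d_\omega\Phi^{\val}-\Phi^{\lin}\wedge\theta .
\end{equation}

A symmetric spinor $W_{ABCD}$ corresponds to a real algebraic Weyl tensor $W_{abcd}$. Let $\cW$ be the $\fp$-valued two-form with
\[
\cW^{\val}=0,\qquad (\cW^{\lin})^a{}_b=\tfrac12W^a{}_{bcd}\,dX^c\wedge dX^d,
\]
and write $\theta^*\cW=\cW(\theta\,\cdot,\theta\,\cdot)$. We define
\begin{equation}\label{Z}
Z=F-\theta^*\cW .
\end{equation}
If $Z=0$, then $\omega$ is the Levi-Civita connection of $g$ and its curvature is $W$. In particular $\Ric(g)=0$.

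\subsection{The inversion}
We identify the cones $\{T_*>R\}$ and $\{t<-|\bx|\}$ by
\[
T_*=-t/\Omega,\qquad \bX=\bx/\Omega .
\]
This map preserves $\varphi$ and the time orientation. We have $\Omega=1/(uv)$ and $r=\Omega\varrho$, and the flat metric in $x$ is $\tilde\eta=\Omega^2\eta$. With $E=x^\mu\partial_{x^\mu}$,
\begin{equation}\label{inv}
\partial_{X^a}=\pm(\Omega\,\partial_{x^a}-2x_aE),\qquad X^a\partial_{X^a}=-E .
\end{equation}
Each $K_I$ is a polynomial conformal Killing field of $\tilde\eta$, and $K_I\Omega/\Omega$ is a polynomial. So the endomorphism $\theta=\mathrm{id}+\Gamma^I\otimes K_I$ and the metric $\tilde g=\theta^*\tilde\eta=\Omega^2g$ are defined for all $x$.

We rescale the spinor metric as $\tilde\epsilon_{AB}=\Omega\epsilon_{AB}$, and put $\psi_{ABCD}=\Omega^{-1}W_{ABCD}$. For $\Psi$ as in Section \ref{sec:3}, define
\[
(P_\Gamma\Psi)^{A'}_{BCD}=\big(\tilde\partial^{AA'}-a^{I\,AA'}\,\Omega^{-1}\cL_{K_I}\Omega\big)\Psi_{ABCD} .
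\]
Here $\tilde\partial$ is the flat connection of $\tilde\eta$, and indices are raised with $\tilde\eta$. We normalize this operator as $P_0$ was normalized.

\begin{lemma}\label{lem:conf}
In the coordinates $x$, the form $\cW=\cW[\psi]$ is linear in $\psi$ and $\bar\psi$ with polynomial coefficients. The operator $\Omega^{-1}\cL_{K_I}\Omega$ is the vector field $K_I$ plus a polynomial matrix.

In the cone, write $\Omega\Psi_{ABCD}=W_{ABCD}+\epsilon_{A(B}S_{CD)}$ with $W$ and $S$ symmetric. Then $P_\Gamma\Psi$ is a nonvanishing smooth multiple of
\begin{equation}\label{confP}
\nabla^A_{A'}W_{ABCD}+\nabla_{A'(B}S_{CD)}+(\Upsilon*S)_{A'BCD},
\end{equation}
where $\Upsilon*S$ is linear in $S$, with coefficients that are smooth in the cone and independent of $\Gamma$.
\end{lemma}

\begin{proof}
The tensor associated with $\psi$ by $\tilde\epsilon$ is $\tilde W_{abcd}=\Omega W_{abcd}$. The components of $\cW$ in a fixed basis of $\fp$ are therefore, up to signs, the two-forms
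\[
\Omega^{-1}\tilde W(\partial_{X^a},\partial_{X^b},\cdot,\cdot),\qquad
\Omega^{-1}\tilde W(\partial_{X^a},E,\cdot,\cdot).
\]
By \eqref{inv} and $E\wedge E=0$, the bivectors $\partial_{X^a}\wedge\partial_{X^b}$ and $\partial_{X^a}\wedge E$ are divisible by $\Omega$. This proves the first assertion.

The operator $\Omega^{-1}\cL_{K_I}\Omega$ is the Lie derivative of a spinor density along a conformal Killing field of $\tilde\eta$. Its zero-order part is linear in $\tilde\partial K_I$, so it is polynomial.

Finally, $\Omega^3\tilde\partial^{AA'}\Psi_{ABCD}-\partial^{AA'}(\Omega\Psi_{ABCD})$ is an expression of order zero in $\Psi$. It vanishes when $\Psi$ is totally symmetric, by the conformal invariance of the massless field equation \cite[\S5.7]{PR}. So it depends only on $S$, and \eqref{nabla} gives \eqref{confP}.
\end{proof}

\section{The reduced system}\label{sec:5}

In this section we fix the gauge by means of $\cK$ and solve the resulting equations. All norms are taken in the coordinates $x$.

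For $K\in\fp$, let $\pi K\in\R^2$ be the transversal part of $K$ at the point $(t,0,0,y)$ of the string. The map $\pi$ is as in Proposition \ref{prop:K}(iii). The transversal part of $K$ at $x$ differs from $\pi K$ by $r$ times an expression with smooth polar coefficients. For $\fp$-valued forms we set
\[
\|\Gamma\|_{\mathbf A^n}=\|\Gamma\|_{\cA^n}+\|r^{-1}\pi\Gamma\|_{\cA^n},\qquad
\|G\|_{\mathbf F^n}=\|G\|_{\cF^n}+\|\pi G\|_{\cA^n}.
\]
We record three consequences, for $n\ge7$.
\smallskip

$\bullet$ By Proposition \ref{prop:K}, the operator $\chi\cK$ is bounded from $\mathbf F^n$ to $\mathbf A^n$.
\smallskip

$\bullet$ If $\Gamma$ is small in $\mathbf A^n$, a Neumann series gives $\theta^{-1}-\mathrm{id}\in\cA^n$. Hence $a\in\cA^n$ and $\pi a\in r\cA^n$. So each vector field $a^I_\mu K_I$ is a combination of the $V_j$ with real coefficients in $\cA^n$. It follows that $P_\Gamma=P_0+\cB$ with $\cB$ as in Proposition \ref{prop:lin}. The coefficients of $\cB$ are Lipschitz functions of $\Gamma$.
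\smallskip

$\bullet$ A form in $\cF^n$ with bounded support and with $G^{\val}=0$ lies in $\mathbf F^n$, because $\pi G\in rH^n\subset\cA^n$. Also $\cA^n\subset\mathbf F^n$. Thus, if
\[
\cN(\Gamma,\psi)=\theta^*\cW[\psi]-\Gamma\wedge\Gamma,
\]
then $\chi\cN$ is a continuous polynomial map from $\mathbf A^n\times\cF^n$ to $\mathbf F^n$. Its only linear term is $\chi\cW[\psi]$.
\smallskip

We start from an approximate solution. It consists of fields $\Gamma_0,\psi_0,E_1,E_2$ supported in a fixed bounded set, with $\psi_0$ symmetric and $E_1,E_2$ forward, such that
\begin{equation}\label{approx}
\begin{gathered}
d\Gamma_0-\cN(\Gamma_0,\psi_0)=E_1,\qquad P_{\Gamma_0}\psi_0=E_2\qquad\text{in }\cD,\\
\|\Gamma_0\|_{\mathbf A^N}+\|\psi_0\|_{\cF^{N+1}}+\|E_1\|_{\mathbf F^N}+\|E_2\|_{H^N}\le\eps .
\end{gathered}
\end{equation}
We seek $\Gamma=\Gamma_0+\Gamma'$ and $\Psi=\psi_0+\Psi'$. Let $\psi$ be the totally symmetric part of $\Psi$. The reduced system is
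\begin{align}
P_\Gamma\Psi'&=-(P_\Gamma-P_{\Gamma_0})\psi_0-E_2,\label{red1}\\
\Gamma'&=\chi\cK G,\qquad G=\chi\big(\cN(\Gamma,\psi)-\cN(\Gamma_0,\psi_0)\big)-E_1 .\label{red2}
\end{align}

\begin{proposition}\label{prop:red}
For small $\eps$, the system \eqref{red1}--\eqref{red2} has a forward solution with
\[
\|\Gamma'\|_{\mathbf A^N}+\|\Psi'\|_{\cY^N}\lesssim\eps .
\]
\end{proposition}

\begin{proof}
Take a forward $\Gamma'$, supported in $\operatorname{supp}\chi$, with $\|\Gamma'\|_{\mathbf A^N}\le C_1\eps$. Solve \eqref{red1} by Proposition \ref{prop:lin}, and let $\mathcal T\Gamma'=\chi\cK G$. Both $\Psi'$ and $\mathcal T\Gamma'$ are forward. Lemma \ref{lem:prod} gives
\[
\|\Psi'\|_{\cY^N}+\|\mathcal T\Gamma'\|_{\mathbf A^N}\le C\eps+C(C_1)\eps^2,
\]
with $C$ independent of $C_1$. So $\mathcal T$ preserves the ball if $C_1=2C$ and $\eps$ is small.

For two points $\Gamma'_1,\Gamma'_2$ of the ball we have
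\[
P_{\Gamma_1}(\Psi_1'-\Psi_2')=-(P_{\Gamma_1}-P_{\Gamma_2})\Psi_2 .
\]
Proposition \ref{prop:lin}, with $n=N-1\ge7$, gives
\[
\|\Psi_1'-\Psi_2'\|_{\cY^{N-1}}\lesssim\|\Gamma_1'-\Gamma_2'\|_{\mathbf A^{N-1}}\|\Psi_2\|_{\cF^N}
\lesssim\eps\|\Gamma_1'-\Gamma_2'\|_{\mathbf A^{N-1}} .
\]
Since $\cN$ has no term that is linear in $\Gamma$ alone, $\mathcal T$ has Lipschitz constant $O(\eps)$ in $\mathbf A^{N-1}$. The ball is complete for this norm, because the $\mathbf A^N$ norm is lower semicontinuous under convergence of distributions. So $\mathcal T$ has a unique fixed point in the ball.
\end{proof}

\section{Propagation of the constraints}\label{sec:6}

We keep the solution of Proposition \ref{prop:red}, and define $W$, $S$ and $Z$ by Lemma \ref{lem:conf} and \eqref{Z}.

\begin{proposition}\label{prop:con}
For small $\eps$, we have $S=0$ and $Z=0$ in $\cD$.
\end{proposition}

Fix $\kappa>0$. Throughout this section $\|\cdot\|$ is the $L^2$ norm on $\cD_{\kappa,\tau}$. Constants written as $C$ do not depend on $\kappa$, while those implicit in $\lesssim$ may. No constant depends on $\tau$. We measure $\fp$-valued forms in the coordinates $x$. On $\cD\cap\{\Omega>\kappa\}$, components in $x$ and in $X$ are comparable, and $\omega$ is bounded.

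In $\cD$, equations \eqref{approx}--\eqref{red2} give $P_\Gamma\Psi=0$ and $Z=d\cK G-G$. By \eqref{sob}, $|G|+r|dG|\lesssim r^{\delta-1}$. Proposition \ref{prop:K} therefore yields
\begin{equation}\label{ZK}
Z=\cK\,dZ\quad\text{in }\cD,
\end{equation}
where $dZ=-dG$ is forward. Put $J_{A'BCD}=\nabla^A_{A'}W_{ABCD}$. By \eqref{confP},
\begin{equation}\label{JS}
J_{A'BCD}=-\nabla_{A'(B}S_{CD)}-(\Upsilon*S)_{A'BCD} .
\end{equation}

The spinor $S$ is a smooth linear function of the trace of $\Psi'$. This trace involves only components of spin $0$ and $\pm1$. Applying Lemma \ref{lem:hardy} to $V^\alpha\Psi'$, we see that $V^\alpha S$ has a square integrable gradient for $|\alpha|\le N-1$. In particular $\nabla S$ and $J$ are square integrable, and $|J|\lesssim r^{-1}$ by \eqref{sob}.

\begin{lemma}\label{lem:Z}
We have
\begin{equation}\label{Zest}
\|r^{\delta-1}S\|+\|r^{\delta-1}Z\|+\|r^{\delta-2}\pi Z\|\lesssim\|\nabla S\| .
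\end{equation}
\end{lemma}

\begin{proof}
The field $S$ is forward. Gronwall's inequality along the rays $\sigma_s$ gives $|S|\lesssim I|\nabla S|$. So \eqref{ray} bounds the first term of \eqref{Zest}. By \eqref{JS}, we also get $\|J\|\lesssim\|\nabla S\|$.

The Bianchi identity $d_\Gamma F=0$ gives
\[
dZ=-[\Gamma,Z]-\Xi,\qquad \Xi=d_\Gamma(\theta^*\cW).
\]
By \eqref{dGamma} and the symmetry $W_{a[bcd]}=0$, we have $\Xi^{\val}=0$ and
\[
(\Xi^{\lin})^a{}_b=\tfrac12\nabla_eW^a{}_{bcd}\,\theta^e\wedge\theta^c\wedge\theta^d
+W^a{}_{bcd}\,\mathsf T^c\wedge\theta^d .
\]
The first term is linear in $J$ and $\bar J$. The second term comes from inserting the vector-valued forms $\mathsf T=Z^IK_I$ and $\theta$ into $\cW$. This operation does not depend on coordinates, so by Lemma \ref{lem:conf} it is regular up to $\Omega=0$. Since $|\psi|\le C\eps r^{\delta-1}$ and $|\Gamma|\le C\eps$, we obtain
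\begin{equation}\label{dZ}
|dZ|+|\Xi|\le C\eps r^{\delta-1}|Z|+C_\kappa|J|,\qquad
|\pi\,dZ|\le C(|Z|+r|\Xi|).
\end{equation}

We first check that $\|r^{\delta-1}Z\|$ is finite. We know that $|dZ|\lesssim r^{-\gamma}$ with $\gamma=2-\delta$. Whenever such a bound holds with $1<\gamma<2$, equation \eqref{ZK} and Proposition \ref{prop:K} give $|Z|\lesssim r^{1-\gamma}$. Then \eqref{dZ} improves $\gamma$ to $\max\{\gamma-\delta,1+\delta/2\}$. After finitely many steps we reach $|Z|\lesssim r^{-\delta/2}$, which is enough.

Now we apply Proposition \ref{prop:K}(i) and (iv) to the restriction of $dZ$ to $\cD_{\kappa,\tau}$. This gives
\[
\|r^{\delta-1}Z\|\le C\|dZ\|\le C\eps\|r^{\delta-1}Z\|+C_\kappa\|J\| .
\]
For $\eps$ small, independently of $\kappa$, the first term on the right is absorbed. Finally, Proposition \ref{prop:K}(iii) and \eqref{dZ} give
\[
\|r^{\delta-2}\pi Z\|\lesssim\|r^{\delta-1}\pi\,dZ\|\lesssim\|r^{\delta-1}Z\|+\|\Xi\|\lesssim\|J\| .\qedhere
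\]
\end{proof}

\begin{lemma}\label{lem:wave}
We have
\[
\|\nabla^a\nabla_aS\|+\sum_{a,b}\|[\nabla_a,\nabla_b]S\|\lesssim\|\nabla S\| .
\]
\end{lemma}

\begin{proof}
The Ricci identity reads $[\nabla_a,\nabla_b]=\mathsf R_{ab}-\mathsf T^c_{ab}\nabla_c$. Here $\mathsf R=W+Z^{\lin}$ and $\mathsf T=Z^{\val}$.

Let $w$ be $W$ or $S$. By \eqref{nabla}, the fields $e_0$ and $e_3$ are bounded combinations of the $V_j$. So \eqref{sob} gives
\[
|w|+|\nabla_0w|+|\nabla_3w|\lesssim r^{\delta-1},\qquad
|\nabla_1w|+|\nabla_2w|\lesssim r^{\delta-2}.
\]
The inversion maps the string to itself, so $|\mathsf T^1|+|\mathsf T^2|\lesssim|\pi Z|+r|Z|$. Hence
\begin{equation}\label{ricci}
\big|[\nabla_a,\nabla_b]w-W_{ab}\cdot w\big|\lesssim r^{\delta-1}|Z|+r^{\delta-2}|\pi Z| ,
\end{equation}
where $W_{ab}\cdot w$ is the action of $W$ as a curvature. For $w=S$ we have $|W_{ab}\cdot S|\lesssim r^{\delta-1}|S|$. So Lemma \ref{lem:Z} bounds the commutators.

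Next we apply $\nabla^{BA'}$ to \eqref{JS}. Since $W$ is symmetric, the left side is a contraction of $[\nabla_a,\nabla_b]W$. The same contraction of $W_{ab}\cdot W$ is a multiple of $W^{ABE}{}_{(C}W_{D)ABE}$. This vanishes, because $W^{ABE}{}_CW_{ABED}$ is antisymmetric in $C,D$. So the left side is bounded by the right side of \eqref{ricci}.

On the other side, $\nabla^{BA'}\nabla_{CA'}$ equals $\frac12\delta^B_C\nabla^a\nabla_a$ up to a commutator. Therefore $\nabla^{BA'}\nabla_{A'(B}S_{CD)}$ equals $\frac23\nabla^a\nabla_aS_{CD}$ up to commutators applied to $S$. The derivative of $\Upsilon*S$ is $O(|\nabla S|+|S|)$. Lemma \ref{lem:Z} now completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:con}]
Using the Euclidean inner product of frame components, we set
\[
\mathsf e=\sum_{a=0}^3|\nabla_aS|^2,\qquad
\mathcal J=\mathsf e\,e_0-2\sum_{j=1}^3\mathrm{Re}\langle\nabla_0S,\nabla_jS\rangle\,e_j .
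\]
The vector field $\mathcal J$ is well defined on the cone, and it is future causal or zero. By \eqref{nabla}, the $e_a$ have bounded divergence with respect to the flat measure. Since $\omega$ is bounded,
\[
|\operatorname{div}\mathcal J|\lesssim\mathsf e+\mathsf e^{1/2}
\Big(|\nabla^a\nabla_aS|+\sum_j|[\nabla_0,\nabla_j]S|\Big).
\]
By Lemma \ref{lem:wave}, the integral of the right side over $\cD_{\kappa,\tau}$ is $\lesssim\|\nabla S\|^2$. We apply the divergence theorem on $\cD_{\kappa,\tau}\cap\{r>s\}$, and examine the four parts of the boundary.

The flux through $t=f(|\bx|)$ is zero. The flux through $t=\tau$ is comparable to the integral of $\mathsf e$ there, since $\tilde g$ is close to $\tilde\eta$.

On $\Omega=\kappa$, we use $|K_I\Omega|\le C\Omega$. It gives $d\Omega\circ\theta^{-1}=d\Omega+O(\eps\Omega)$, and so
\begin{equation}\label{null}
\tilde g^{-1}(d\Omega,d\Omega)=4\Omega\,(1+O(\eps))
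\end{equation}
uniformly in $\cD$. This part of the boundary is therefore spacelike and lies to the future, and its flux has the favourable sign.

On the cylinder $r=s$ we have $|\mathcal Jr|\lesssim r\mathsf e+|\nabla_0S||\nabla S|$, because $e_0r=O(r)$. Also $|\nabla_0S|\lesssim|S|+\sum_j|V_jS|$, and these fields have square integrable gradients. So \eqref{log} gives $\|\nabla_0S(s)\|\lesssim|\log s|^{1/2}$ for small $s$. Now $\int_0s\|\nabla S(s)\|^2ds$ is finite, whereas $\int_0ds/(s|\log s|)$ diverges. Hence there is a sequence $s\to0$ along which
\[
s\,|\log s|^{1/2}\|\nabla S(s)\|\to0 .
\]
The flux through the cylinder tends to zero along this sequence.

Let $\mathsf E(\tau)$ be the integral of $\mathsf e$ over $\cD\cap\{\Omega>\kappa,\ t=\tau\}$. This function is integrable, and we have shown that
\[
\mathsf E(\tau)\lesssim\int_{-\infty}^\tau\mathsf E(t)\,dt .
\]
Gronwall's inequality gives $\nabla S=0$. Lemma \ref{lem:Z} then gives $S=0$ and $Z=0$. Since $\kappa$ and $\tau$ are arbitrary, the proposition follows.
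\end{proof}

\section{The proof of Theorem \ref{thm:main}}\label{sec:7}

We first build an approximate solution from the data, and then read off the global properties of the exact solution.

\subsection{The approximate solution}
For $R\ge3$, the metric of \eqref{static} takes the Kerr--Schild form $\eta_{ab}dX^adX^b-(2M/R)\,du^2$. Put $\ell_a=\partial_au$ and $n_a=\partial_aR$. Then
\begin{equation}\label{KS}
\theta^a=dX^a-\frac MR\ell^adu,\qquad
\omega_{ab}=\frac MR(\ell_b\,d\ell_a-\ell_a\,d\ell_b)+\frac M{R^2}(\ell_an_b-\ell_bn_a)\,du
\end{equation}
are an orthonormal coframe and its connection. Indeed, $d\theta+\omega\wedge\theta=0$ follows from $\ell^a\ell_a=0$ and $d\ell_a\wedge dX^a=0$. This coframe differs from \eqref{static} by a radial boost of size $O(M)$.

We interpolate the boost over $2\le R\le3$. This gives a stationary Schwarzschild coframe on $R\ge1$, which equals $\theta_0$ for $1\le R\le2$ and equals \eqref{KS} for $R\ge3$. Together with $\theta_0$ it defines a coframe on $\{|T|<1\}\cup\{R>1\}$. Let $\widehat\Gamma$ and $\widehat\psi$ be its Poincar\'e connection and its rescaled Weyl spinor.

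These fields continue analytically across $\{t=-|\bx|<0\}$. Indeed, $u$, $1/R$ and $X^a/R$ are analytic functions of $x$ there. So \eqref{KS} shows that $\omega$ and the translation part $\theta-dX-\omega X$ are analytic one-forms. By spherical symmetry, the Weyl spinor has only one component in a radial null frame. It has boost weight zero and equals $\pm MR^{-3}$. The corresponding component of $\widehat\psi$ is $\pm M\Omega^{-3}R^{-3}=\pm M|\bx|^{-3}$. The field equations, and the vanishing of $\pi\widehat\Gamma$ on the axis, persist under this continuation.

We now choose $f$. The plane $T_*=4$ corresponds to the graph of
\[
f_0(|\bx|)=-\tfrac18-\big(\tfrac1{64}+|\bx|^2\big)^{1/2}.
\]
Let $f(0)=f_0(0)$ and $f'=\phi f_0'$. Here $0\le\phi\le1$ is smooth, even and compactly supported, and equals $1$ exactly on the interval that corresponds to $R\le3/2$. Let
\[
\Sigma=\{t=f(|\bx|)<-|\bx|\}.
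\]
This spacelike hypersurface coincides with $\{T=0\}$ for $R\le3/2$ and then bends up to null infinity. On it, $T_*-4\gtrsim R$ for $R\ge2$. So $\Sigma\subset\{T\ge0\}$ for small $M$. Moreover, every point of $\{T>0\}\setminus\cD$ satisfies $R>3/2$ and $u\le5/2$.

Choose a cutoff $\zeta$ that equals $1$ near $\overline\Sigma$ and is supported where $\widehat\Gamma$ and $\widehat\psi$ are defined. Set
\[
\Gamma_0=\zeta\widehat\Gamma,\qquad \psi_0=\zeta\widehat\psi .
\]
On compact subsets of the cone, the inversion preserves the module generated by the $V_j$. So condition (a) and $\delta<\delta_0$ give
\[
\|\Gamma_0\|_{\mathbf A^N}+\|\psi_0\|_{\cF^{N+1}}\lesssim\eps .
\]
Here the bound for $\varrho^{-1}(\theta_0-dX)^\perp$ is what controls $r^{-1}\pi\Gamma_0$.

Before the cutoff, the error $d\widehat\Gamma-\cN(\widehat\Gamma,\widehat\psi)$ has value zero at the base point, and its linear part is the Ricci part of the curvature. By the Bianchi identity, $P_{\widehat\Gamma}\widehat\psi$ is linear in $\nabla\Ric$. By (a), these errors are $O(\eps)$ in $\mathbf F^N$ and $H^N$, respectively. The additional terms produced by $\zeta$ obey the same bounds, by Lemma \ref{lem:prod}.

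Finally, multiply the errors of $(\Gamma_0,\psi_0)$ by a cutoff that equals $1$ near $\overline{\cD}$ and whose support meets $\{t=f\}$ only in the interior of $\{\zeta=1\}$. By (b) and (c), the resulting fields vanish to order $N$ on $\{t=f\}$. We may therefore replace them by zero on $\{t<f\}$ without increasing their norms. This defines $E_1$ and $E_2$, and proves \eqref{approx} with $C\eps$ in place of $\eps$.

\subsection{Decay and completeness}
We apply Propositions \ref{prop:red} and \ref{prop:con}. We define $\theta$ by \eqref{theta} in $\overline\cD\cap\{\Omega>0\}$, and by the stationary Schwarzschild coframe in the rest of $\{T\ge0\}$. The correction $\Gamma'$ is forward and of class $C^{N-3}$ off the string. So the two definitions fit together, the metric is Ricci-flat, and it has the prescribed Cauchy data.

By \eqref{sob}, in $\cD$ we have
\begin{equation}\label{final}
|V^\alpha\Gamma|+r^{-1}|V^\alpha\pi\Gamma|+r^{1-\delta}|V^\alpha\psi|\le C\eps,\qquad |\alpha|\le N-4 .
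\end{equation}
This proves (i).

The Jacobian $\partial x/\partial X$ is $\Omega$ times a radial boost with factor $v/u$, so its norm is at most $Cu^{-2}$. Since $|K_I(X)|\le Cv$, and $u$ is bounded below in $\cD$, \eqref{final} gives the first two estimates of \eqref{decay}. The components of a Weyl tensor have boost weight at most $2$. Hence
\[
|\Riem|\le C\Omega^3(v/u)^2|\psi|\le C\eps(uv)^{-3}(v/u)^2\Big(\frac\varrho{uv}\Big)^{\delta-1},
\]
which is the third estimate. Outside $\cD$ the metric is Schwarzschild and $u\le5/2$, so \eqref{decay} is clear there. This proves (ii).

The metric $\tilde g=\Omega^2g$ is Lorentzian and of class $C^{N-3}$ in a neighbourhood of $\overline\cD$, off the string. By \eqref{null}, the hypersurface $\{\Omega=0\}$ is null. The remaining part of null infinity is that of the Schwarzschild metric. This gives the conformal extension.

Let $c(s)$ be a future causal geodesic. If it never enters $\cD$, it stays in the Schwarzschild region $R\ge3/2$, and there it is complete unless it reaches the axis. Suppose that it enters $\cD$, say at $s=0$. It cannot leave through $\Sigma$, which is spacelike. Since $\tilde g$ is close to $\tilde\eta$ and $\cD$ is bounded, the Euclidean length of $c$ in the coordinates $x$ is bounded. Hence
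\[
\int|\Gamma(\dot c)|\,ds\le C\eps .
\]
On the universal cover, the frame components $w=\theta(\dot c)$ and the position $X$ satisfy
\[
\dot w=-\Gamma^{\lin}(\dot c)\,w,\qquad \dot X=w-\Gamma^I(\dot c)K_I(X).
\]
Gronwall's inequality shows that $w$ is bounded and that $|X(s)|\lesssim1+s$. If the parameter interval is finite, then $w$ and $X$ have bounded variation, so they have finite limits. The geodesic can then be continued unless its limit lies on the string. This proves (iii), and completes the proof of Theorem \ref{thm:main}. \qed

\subsection{The existence of initial data}
We finish by showing that Definition \ref{def:data} admits gravitational waves with arbitrary angular dependence. The argument is a version of Corvino's construction \cite{Co}. Let $\gamma_0$ be the flat metric on $\R\times C_\beta$. Recall that every ball carries an infinite-dimensional space of compactly supported transverse traceless tensors, for instance linearized Cotton--York tensors.

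\begin{proposition}\label{prop:data}
Let $h_1$ be a smooth transverse traceless tensor, invariant under $Y\mapsto-Y$ and compactly supported in $\{\varrho>0,\ R<1/2\}$. For small $s$ there is an initial datum of size $O(s)$ whose second fundamental form vanishes and whose induced metric is $\gamma_0+sh_1+O(s^2)$.
\end{proposition}

\begin{proof}
Choose a smooth solid torus of revolution $U\Subset\{\varrho>0,\ R<1/2\}$ that is symmetric in $Y$ and contains $\operatorname{supp}h_1$. The angular mean of a tensor on the cone can be regarded as an axisymmetric tensor on $\R^3$. For large $n$, let $\mathcal H^n$ be the space of tensors, invariant under $Y\mapsto-Y$, with the following two properties. The angular mean lies in the ordinary Sobolev space $W^{n,2}(\R^3)$ and is supported in $R\le1/2$. The remainder lies in $W^{n,2}$ and is supported in $\overline U$.

Fix a smooth function $\mu(R)$ that vanishes near $0$ and equals $1$ for $R\ge1/2$. Put
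\[
\gamma_M=\gamma_0+\big((1-2M\mu/R)^{-1}-1\big)dR^2 .
\]
The map $(h,M)\mapsto\mathrm{Scal}(\gamma_M+h)$ is smooth from a neighbourhood of $0$ in $\mathcal H^{n+2}\times\R$ to $\mathcal H^n$. Its differential at $0$ is
\[
(h,M)\mapsto Lh+4M\mu'/R^2,\qquad Lh=\operatorname{div}\operatorname{div}h-\Delta\operatorname{tr}h .
\]

We claim that this differential is onto. On a smooth bounded domain, Ne\v cas' inequality \cite{Ne} states that
\[
\|w\|_{W^{-n,2}}\lesssim\|\partial w\|_{W^{-n-1,2}}+\|w\|_{W^{-n-1,2}} .
\]
The tensor $L^*w=\partial^2w-(\Delta w)\gamma_0$ determines the Hessian of $w$. Applying the inequality twice and using compactness, we see that $L^*$ has closed range. So the range of $L:W_0^{n+2,2}\to W_0^{n,2}$ is the annihilator of the functions with vanishing Hessian.

On $U$ these functions are spanned by $1$ and $Y$, because the holonomy is nontrivial. Both are orthogonal to every function with zero angular mean. On the ball $\{R<1/2\}\subset\R^3$, an axisymmetric function that is even in $Y$ is orthogonal to the linear functions, and its integral can be cancelled by the choice of $M$. Since $L$ commutes with the rotations and the reflection, the claim follows.

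We have $Lh_1=0$. The implicit function theorem therefore gives scalar-flat metrics $\gamma_M+h$ with $h=sh_1+O(s^2)$ and $M=O(s^2)$. They are axisymmetric near the string and Schwarzschild for $R\ge1/2$.

Take such a metric with zero second fundamental form, lapse $(1-2M\mu/R)^{1/2}$ and zero shift. The evolution equations determine the time derivatives of the spatial metric at $T=0$. Let $g_0$ be the spacetime metric given by the Taylor polynomial of degree $N+4$. By the constraints and the contracted Bianchi identity, it satisfies (b). It is static Schwarzschild for $R\ge1/2$.

Near the string, $g_0$ comes from an axisymmetric metric on $\R^{1+3}$, as regular as we wish if $n$ is large. On the axis this metric is block diagonal, and its transversal block is $-c(T,Y)^2$ times the Euclidean one. Here $c=1+O(s^2)$, and $c=1$ for $|Y|\ge1/2$. Replacing $\varrho$ by $c\varrho$ near the axis, through a diffeomorphism supported in $R<1$, we arrange that $c=1$. The coframe $\theta_0=(\eta^{-1}g_0)^{1/2}$ then satisfies (a) and (c) with $\eps=O(s)$.
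\end{proof}

\end{document}
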